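\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\title[Local limit theorems and C*-simplicity]{Local limit theorems and C*-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Stab}{Stab}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}

\begin{document}

\begin{abstract}
We ask which groups carry a random walk satisfying the local limit theorem $p_n\sim CR^{-n}n^{-3/2}$ that is familiar from hyperbolic and relatively hyperbolic groups.
We prove that a non-amenable group carrying such a symmetric walk is C*-simple modulo a finite normal subgroup.
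The converse holds for groups having an extreme boundary with an amenable stabilizer, such as non-degenerate amalgams over amenable subgroups.
Allowing non-summable weights, we obtain a criterion valid for every countable group: $\Gamma$ is C*-simple modulo a finite normal subgroup if and only if $\Gamma\times F_2$ carries a weight satisfying this local limit theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random walks and local limit theorems}
Let $\Gamma$ be a countable group and let $\mu$ be a symmetric probability measure on $\Gamma$.
We call $\mu$ admissible if its support generates $\Gamma$.
The transition probabilities of the associated random walk are $p_n(x,y)=\mu^{*n}(x^{-1}y)$, and its Green function is
$$G(x,y|r)=\sum_{n\geq0}r^np_n(x,y).$$
We write $R_\mu$ for the radius of convergence of this series.
A local limit theorem is an asymptotic formula
\begin{equation}\label{LLT}
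p_n(e,e)\sim CR_\mu^{-n}n^{-\alpha},\qquad C>0.
\end{equation}
Kesten's theorem \cite{Kesten} tells us what the exponential factor says about the group: $R_\mu>1$ exactly when $\Gamma$ is non-amenable.
This paper is about what the polynomial factor says.

On non-amenable groups, the value $\alpha=3/2$ appears again and again.
For finitely supported aperiodic walks, it was obtained on free groups by P.~Gerl and W.~Woess \cite{GerlWoess} and S.~Lalley \cite{Lalley}, on cocompact Fuchsian groups by S.~Gou\"ezel and S.~Lalley \cite{GouezelLalley}, and on all non-elementary hyperbolic groups by S.~Gou\"ezel \cite{Gouezel}.
On relatively hyperbolic groups, M.~Dussaule proved it up to bounded factors for spectrally positive-recurrent walks \cite{Dussaule1}, and in the precise form for walks that are not spectrally degenerate \cite{Dussaule2}.
We say that $\mu$ satisfies the \emph{$3/2$ law} if~(\ref{LLT}) holds with $\alpha=3/2$.

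D.~Cartwright \cite{Cartwright} showed that $\alpha$ can depend on $\mu$, already on free products.
The question that concerns the group alone is therefore whether \emph{some} admissible walk satisfies the $3/2$ law.
The results above all start from a hyperbolic geometry.
We show that the relevant obstruction is of a different nature.

\medskip
A group is \emph{C*-simple} if its reduced C*-algebra is simple; this includes the trivial group.
We write $\Rad(\Gamma)$ for the largest amenable normal subgroup of $\Gamma$.

\begin{definition}
A group $\Gamma$ is almost C*-simple if $\Rad(\Gamma)$ is finite and $\Gamma/\Rad(\Gamma)$ is C*-simple.
\end{definition}

The formula~(\ref{LLT}) is unaffected by rescaling $\mu$, and it makes sense as soon as $\mu$ defines a bounded convolution operator.
We write $\|f\|$ for the norm of convolution by $f$ on $\ell^2(\Gamma)$.

\begin{definition}
A weight on $\Gamma$ is a symmetric function $\mu:\Gamma\to[0,\infty)$ such that $\|\mu\mathbf 1_{\Gamma\setminus F}\|\to0$ as the finite set $F$ increases to $\Gamma$.
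\end{definition}

Every symmetric probability measure is a weight.
We use the same notation and terminology for weights as for measures, so that $R_\mu=1/\|\mu\|$.
As usual, $f\lesssim g$ means that $f\leq Cg$ for some constant $C$.

\begin{theorem}\label{thmnecessary}
Let $\Gamma$ be a countable non-amenable group and let $\mu$ be an admissible weight on $\Gamma$.
Then $p_n(e,e)\lesssim R_\mu^{-n}n^{-3/2}$.
If
$$\limsup_{n\to\infty}\ n^{3/2}R_\mu^np_n(e,e)>0,$$
then $\Gamma$ is almost C*-simple.
\end{theorem}

The upper bound, which was conjectured for transient transitive graphs and proved for certain non-unimodular ones in \cite{Tang}, comes out of the argument.
The point of the theorem is the case of equality.
It shows, for instance, that the finitely generated simple groups constructed by A.~Le~Boudec \cite{LeBoudec} carry no admissible symmetric walk satisfying the $3/2$ law, although they act on trees and have trivial amenable radical.

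The obstruction is exact, in the following two senses.

\begin{theorem}\label{thmcriterion}
A countable group $\Gamma$ is almost C*-simple if and only if $\Gamma\times F_2$ carries an admissible weight satisfying the $3/2$ law.
\end{theorem}

\begin{theorem}\label{thmboundary}
Let $\Gamma$ be a countable group having an extreme boundary in which some point has an amenable stabilizer.
Then $\Gamma$ is almost C*-simple if and only if it carries an admissible symmetric probability measure satisfying the $3/2$ law.
\end{theorem}

Extreme boundaries are defined in Section~\ref{Sectiongroups}.
Theorem~\ref{thmboundary} applies to all non-degenerate amalgams and non-ascending HNN extensions over amenable subgroups, and both cases occur in this class \cite{HarpePreaux,LeBoudec}.

These results follow from two statements on the Green function.
For $r<R_\mu$, set
$$I(r)=\sum_{x\in\Gamma}G(e,x|r)^2=\sum_{n\geq0}(n+1)r^np_n(e,e).$$
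This is the Poincar\'e-type series $I^{(1)}(r)$ of \cite[Section~3]{Dussaule1}.

\begin{theorem}\label{thmGreen1}
Under the standing assumptions of Theorem~\ref{thmnecessary}, $(R_\mu-r)I(r)^2$ is bounded.
It tends to $0$ as $r\to R_\mu$ unless $\Gamma$ is almost C*-simple.
\end{theorem}

\begin{theorem}\label{thmGreen2}
Let $\Gamma_0$ be a countable C*-simple group and let $\Lambda$ be a countable group with a topologically free extreme boundary.
There is an everywhere positive weight $\mu$ on $\Gamma_0\times\Lambda$ such that $(R_\mu-r)I(r)^2$ has a finite positive limit as $r\to R_\mu$.
If $\Gamma_0$ is trivial, $\mu$ can be chosen to be a probability measure.
\end{theorem}

Let us be clear about what is left open.
The measures we construct have infinite support, and we do not determine when finite support is possible.
The weights in Theorem~\ref{thmcriterion} need not be summable, and we do not know whether the factor $F_2$ can be removed.

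\medskip
C*-simplicity has been characterized by boundary actions \cite{KalantarKennedy}, and by confined subgroups and averaging properties \cite{Kennedy,Haagerup}.
Y.~Hartman and M.~Kalantar \cite{HartmanKalantar} characterized it by the existence of a random walk with a unique stationary state.
For groups with rapid decay, see also \cite{AGKP}, which uses return probabilities on Schreier graphs of centralizers.

\subsection{Organization of the paper}
Section~\ref{Sectiongroups} collects what we need about groups.

In Section~\ref{SectionGreen}, we construct conformal measures on the space of harmonic functions at $R_\mu$.
This carries over to arbitrary groups part of the analogy with Patterson--Sullivan theory drawn in \cite[Section~3.3]{Dussaule1}.
We also show that the pointwise square of the Green function is a bounded operator, using a theorem of S.~Chen on inverse $M$-matrices.
This bound takes the place of hyperbolicity.

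Theorem~\ref{thmGreen1} is proved in Section~\ref{Sectioncut}.
We count tripods by a second moment argument, modelled on the comparison of $G''$ with $(G')^3$ in \cite{Gouezel} and \cite[Proposition~5.6]{Dussaule1}.
In the case of equality, the Doob-transformed walk visits each of infinitely many points with probability bounded below, as it would under Ancona inequalities.
This forces the harmonic functions to have finite stabilizers.

Theorem~\ref{thmGreen2} is proved in Section~\ref{Sectionconstruction} by adding, infinitely many times, generators that are almost free from the previous ones.
The operator $L$ used there comes from U.~Haagerup and G.~Pisier \cite{HaagerupPisier}, and its combination with extreme boundaries and Powers averaging follows N.~Ozawa's work on selflessness \cite{Ozawa}.
The norm estimate is in the spirit of F.~Lehner \cite{Lehner}, and the bookkeeping is the additivity of Voiculescu's $R$-transform \cite{Voiculescu}.

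Section~\ref{SectionTauberian} contains the Tauberian arguments and the proofs of Theorems~\ref{thmnecessary}, \ref{thmcriterion} and~\ref{thmboundary}.

\section{C*-simple groups and extreme boundaries}\label{Sectiongroups}
We identify a function on $\Gamma$ with its convolution operator, and an element of $\Gamma$ with its translation operator.
The canonical trace is $\tau(f)=f(e)$.
We will use freely that the norm of a matrix with non-negative entries is an increasing function of the entries, and that it is the top of the spectrum when the matrix is symmetric.

Let $\Sub(\Gamma)\subset\{0,1\}^\Gamma$ be the compact space of subgroups of $\Gamma$.
A uniformly recurrent subgroup is a minimal closed conjugation invariant subset of $\Sub(\Gamma)$.
A subgroup is confined if the closure of its conjugacy class does not contain $\{e\}$.

\begin{theorem}[\cite{Kennedy}; see also \cite{Haagerup} for (4)]\label{thmKennedy}
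The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is C*-simple.
\item The only uniformly recurrent subgroup consisting of amenable subgroups is $\{\{e\}\}$.
\item $\Gamma$ has no amenable confined subgroup.
\item For every $b$ in the reduced C*-algebra and every $\epsilon>0$, there are $u_1,\dots,u_m\in\Gamma$ with $\|\frac1m\sum_iu_i^{-1}bu_i-\tau(b)\|<\epsilon$.
\end{enumerate}
\end{theorem}

We call a subgroup \emph{persistent} if every subgroup in the closure of its conjugacy class is infinite.

\begin{lemma}\label{lemmapersistent}
A countable group is almost C*-simple if and only if it has no amenable persistent subgroup.
\end{lemma}

\begin{proof}
An infinite amenable radical is persistent, so we may assume that $\Rad(\Gamma)$ is finite.
Let $\bar\Gamma=\Gamma/\Rad(\Gamma)$.
The image in $\bar\Gamma$ of an amenable persistent subgroup is amenable and confined, so its existence prevents $\bar\Gamma$ from being C*-simple.

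Conversely, if $\bar\Gamma$ is not C*-simple, it has a non-trivial amenable uniformly recurrent subgroup $\mathcal H$.
Suppose that a member of $\mathcal H$ has finite order $m$.
By minimality, all members have order at most $m$.
Then $\mathcal H$ is countable and compact, so it has an isolated point, and it is finite by minimality.
By Dietzmann's lemma, its members generate a finite normal subgroup.
This is impossible, since $\Rad(\bar\Gamma)$ is trivial.
Hence all members of $\mathcal H$ are infinite, and the preimage of any of them is amenable and persistent.
\end{proof}

An \emph{extreme boundary} of $\Gamma$ is a Hausdorff space $X$ with at least three points, on which $\Gamma$ acts by homeomorphisms, such that for all non-empty open sets $U,V$, some $x\in\Gamma$ satisfies $x(X\setminus U)\subset V$.
We do not require compactness.
Such a space has no isolated point, and $\Gamma$ contains $F_2$ by ping-pong.
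The action is \emph{topologically free} if no non-trivial element fixes a non-empty open set pointwise.

The basic example is the limit set of an action on a hyperbolic space with two independent loxodromic elements.
The boundary of $F_2$ is a topologically free extreme boundary.
For an action on a tree with amenable edge stabilizers, the stabilizers of ends are amenable.

\begin{lemma}\label{lemmafree}
Suppose that $\Gamma$ is almost C*-simple and has an extreme boundary $X$ with an amenable point stabilizer $H$.
Then the kernel $N$ of the action is finite, and $\Gamma/N$ acts topologically freely.
\end{lemma}

\begin{proof}
The kernel is amenable and normal, hence finite.
Suppose that $g\notin N$ fixes a non-empty open set $U$ pointwise.
Choose disjoint non-empty open sets $V_1,V_2,\dots$ and elements $x_i$ with $x_i(X\setminus U)\subset V_i$.
The element $g_i=x_igx_i^{-1}$ acts non-trivially and fixes every point outside $V_i$.
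Thus the $g_i$ are distinct, and each conjugate of $H$ contains all of them but at most one.
This property passes to limits in $\Sub(\Gamma)$.
So $H$ is persistent, contradicting Lemma~\ref{lemmapersistent}.
\end{proof}

\section{Preliminary results on the Green function}\label{SectionGreen}
In this section and the next, $\Gamma$ is non-amenable and $\mu$ is an admissible weight.
We write $R=R_\mu$, $G_r(x,y)=G(x,y|r)$ and $G_r(x)=G_r(e,x)$.

\subsection{Conformal measures}
A positive function $h$ on $\Gamma$ is \emph{harmonic} if $h(x)=R\sum_y\mu(x^{-1}y)h(y)$ for all $x$.
We normalize such functions by $h(e)=1$, and we set $h_x(y)=h(xy)/h(x)$.
The \emph{$h$-process} is the Markov chain $(X_n)$ with transition probabilities $R\mu(x^{-1}y)h(y)/h(x)$.
We write $\Prob_h$ and $\E_h$ for its law and expectation when it starts at $e$.

A probability measure $\nu$ on the set of normalized harmonic functions is \emph{conformal} if
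\begin{equation}\label{conformal}
\int\varphi(h_x)h(x)^2\,d\nu(h)=\int\varphi(h)\,d\nu(h)
\end{equation}
for every $x\in\Gamma$ and every Borel function $\varphi\geq0$.
In particular $\int h(x)^2d\nu=1$, and the maps $h\mapsto h_x$ preserve null sets.
Applying~(\ref{conformal}) to $\varphi(h)h(x^{-1})$ gives $\int\varphi(h_x)h(x)d\nu=\int\varphi(h)h(x^{-1})d\nu$.
Summing against the symmetric function $R\mu$, we get
\begin{equation}\label{stationary}
\int\E_h[\varphi(h_{X_1})]\,d\nu=\int\varphi\,d\nu.
\end{equation}

\begin{lemma}\label{lemmaconformal}
Conformal measures exist.
If $\Gamma$ is not almost C*-simple, there is a conformal measure for which almost every $h$ is invariant under left translation by an infinite subgroup.
\end{lemma}

\begin{proof}
Let $H$ be an amenable subgroup, chosen persistent if $\Gamma$ is not almost C*-simple.
Let $Y=H\backslash\Gamma$, and define $Pf(y)=\sum_x\mu(x)f(yx)$ on $\ell^2(Y)$.
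Since $H$ is amenable, $\ell^2(Y)$ is weakly contained in the regular representation, so $\|P\|\leq1/R$.
The diagonal entries of $P^n$ are at least $p_n(e,e)$, so $\|P\|=1/R$.

For $r\in[R/2,R)$, the operator $(1-rP)^{-1}$ has positive entries and norm $(1-r/R)^{-1}$.
Apply it to a non-negative unit vector on which it attains at least half of its norm, and normalize the result.
This gives a positive unit vector $f_r$ with
\begin{equation}\label{almosteigenvector}
f_r\geq rPf_r,\qquad\|(1-rP)f_r\|_2\leq2(1-r/R).
\end{equation}

Let $\Omega$ be the set of positive functions $h$ with $h(e)=1$ and $h(x)\geq\frac R2\sum_y\mu(x^{-1}y)h(y)$ for all $x$.
By admissibility, each value $h(x)$ is bounded above and away from $0$ on $\Omega$.
By Fatou's lemma, $\Omega$ is compact for pointwise convergence.
Choose $y\in Y$ with probability $f_r(y)^2$, and let $\nu_r$ be the law of
$$\big(f_r(y\,\cdot)/f_r(y),\ \Stab(y)\big)\in\Omega\times\Sub(\Gamma).$$
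The change of variables $y\mapsto yx$ shows that the first marginal of $\nu_r$ satisfies~(\ref{conformal}).
Let $\nu$ be a weak limit point of $\nu_r$ as $r\to R$.
Its first marginal satisfies~(\ref{conformal}) too.

By~(\ref{almosteigenvector}), $\nu$-almost every $h$ satisfies $h(e)\geq R\sum_x\mu(x)h(x)$.
Moreover,
$$\sum_x\mu(x)\int h(x)\,d\nu_r=\langle Pf_r,f_r\rangle\longrightarrow1/R,$$
and the terms with $x\notin F$ contribute at most $\|\mu\mathbf 1_{\Gamma\setminus F}\|$, uniformly in $r$.
Hence $R\sum_x\mu(x)\int h(x)d\nu=1$.
So almost every $h$ is harmonic at $e$, and therefore everywhere by~(\ref{conformal}).

Finally, $\nu_r$ is carried by the closed set of pairs $(h,H')$ such that $h$ is left $H'$-invariant and $H'$ lies in the closure of the conjugacy class of $H$.
The same is true of $\nu$.
\end{proof}

The next lemma is due to Y.~Guivarc'h for probability measures; see \cite[Theorem~7.8]{Woess}.

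\begin{lemma}\label{lemmatransient}
The number $G_*=G_R(e)$ is finite, and $G_R(x)\to0$ as $x\to\infty$.
\end{lemma}

\begin{proof}
Let $h$ be harmonic.
If $G_*=\infty$, the $h$-process is recurrent, so $h$ is the only normalized harmonic function.
Then $h_x=h$ for all $x$, that is, $h$ is a character.
By symmetry $1/h$ is harmonic as well, so $h=1$.
Thus $R\mu$ is a probability measure of norm $1$, contradicting Kesten's theorem.

By Cauchy--Schwarz, $p_{2n}(e,x)\leq p_{2n}(e,e)$ and $Rp_{2n+1}(e,x)\leq p_{2n}(e,e)$.
So the series defining $G_R$ converges uniformly, and its terms lie in $\ell^2(\Gamma)$.
\end{proof}

The probability that the $h$-process started at $x$ ever visits $w$ is
\begin{equation}\label{hitting}
q_w(x)=\frac{G_R(x,w)h(w)}{G_*h(x)}\leq1.
\end{equation}

\subsection{The square of the Green function}
An inverse $M$-matrix is an invertible matrix with non-negative entries whose inverse has non-positive off-diagonal entries.
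We use the following result.

\begin{theorem}[\cite{Chen}; see also \cite{DMS}]\label{thmChen}
The entrywise square of a finite inverse $M$-matrix is an inverse $M$-matrix.
\end{theorem}

Set $W_r(x)=G_r(x)^2$.
The $\ell^1$ norm of $W_r$ is $I(r)$, which may blow up as $r\to R$.
Its operator norm does not.

\begin{proposition}\label{propsquare}
We have $M:=\sup_{r<R}\|W_r\|<\infty$.
\end{proposition}

\begin{proof}
By monotonicity, we may assume $r\in[R/2,R)$. Write $W=W_r$.
As an operator, $G_r=(1-r\mu)^{-1}\geq1/2$.
By the Schur product theorem, $W\geq G_r(e)/2\geq1/2$, so $W$ is invertible.

For a finite set $A$, the restriction of $G_r$ to $A\times A$ is $(1-P_A)^{-1}$, where $P_A\geq0$ is the kernel of first return to $A$ for $r\mu$.
It is thus an inverse $M$-matrix, and so is the restriction $W_A$ of $W$, by Theorem~\ref{thmChen}.
For finitely supported real $f$ and large $A$,
$$\langle W_A^{-1}f,f\rangle=\sup_{f'\in\ell^2(A)}\big(2\langle f,f'\rangle-\langle Wf',f'\rangle\big),$$
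which increases to $\langle W^{-1}f,f\rangle$ as $A$ increases to $\Gamma$.
So the entries of $W_A^{-1}$ converge to those of $W^{-1}$.
It follows that $W^{-1}=d\delta_e-Q$ with $Q\geq0$ pointwise.
Summing the identity $dW=\delta_e+W*Q$ over $\Gamma$ gives $\|Q\|_1=d-1/I(r)<d$.
Hence the operators $\kappa_t=\exp(-tW^{-1})$ are convolutions by sub-probability measures.
They are positive definite, and $W=\int_0^\infty\kappa_t\,dt$.

We claim that $\epsilon_r(T)=\int_T^\infty\kappa_t(e)dt$ tends to $0$ as $T\to\infty$, uniformly in $r$.
Indeed, $\epsilon_r(T)=\sum_x\kappa_T(x)W(x)$, and this is non-increasing in $T$.
So for every $\eta>0$,
$$\epsilon_r(T)\leq\frac1T\int_0^T\sum_x\kappa_t(x)W(x)\,dt\leq\eta+\frac1T\sum_{x:\,G_R(x)^2>\eta}G_R(x)^4.$$
The last sum is finite by Lemma~\ref{lemmatransient}, and the claim follows.

Since $\Gamma$ is non-amenable, there are a finite set $S$ and $c>0$ such that every real unit vector $f$ satisfies $\langle xf,f\rangle\leq1-c$ for some $x\in S$.
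Fix such $f$ and $x$, and let $\delta=\langle W^{-1}f,f\rangle$.
Then
$$1-t\delta\leq\langle\kappa_tf,f\rangle\leq1-c\kappa_t(x).$$
Using this for $t\leq T$, and $\kappa_t(x)\leq\kappa_t(e)$ for $t>T$, we get
$$\min_SW_{R/2}\leq W(x)\leq\frac{T^2\delta}{2c}+\epsilon_r(T).$$
The left side is positive.
Choosing $T$ large, independently of $r$ and $f$, we obtain a uniform positive lower bound on $\delta$.
\end{proof}

\section{Cut points}\label{Sectioncut}
Fix a conformal measure $\nu$. For $r<R$, set
$$u(w)=u_{r,h}(w)=G_r(w)h(w),\qquad J(r)=\int\sum_wu(w)^4\,d\nu.$$
By~(\ref{hitting}) and~(\ref{conformal}),
\begin{equation}\label{basicu}
u\leq G_*,\qquad\int\sum_wu(w)^2\,d\nu=I(r).
\end{equation}

Let $s=r/R$, and let $T,T'$ be independent of each other and of the $h$-process, with $\Prob(T\geq n)=\Prob(T'\geq n)=s^n$ for $n\geq0$.
Let $V(w)$ and $V'(w)$ be the numbers of visits to $w$ during the time intervals $[0,T]$ and $[T,T+T']$ respectively.
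Note that $\E_h[V(w)]=u(w)$.

\subsection{A second moment inequality}

\begin{proposition}\label{propsecondmoment}
For every $r\in(0,R)$,
$$(1-r/R)\,I(r)^2\leq4M\sqrt{J(r)/I(r)}.$$
\end{proposition}

\begin{proof}
We omit $r$ from the notation. Consider
$$Z=\sum_wu(w)V(w)V'(w).$$
Given $X_T$, the families $V$ and $V'$ are independent, and the Markov property gives
\begin{align*}
\E_h[V(w)\mathbf 1_{X_T=x}]&=(1-s)G(e,w)G(w,x)h(x),\\
\E_h[V'(w)\mid X_T=x]&=G(x,w)h(w)/h(x).
\end{align*}
Multiplying and summing over $x$, we find $\E_h[V(w)V'(w)]=(1-s)I\,u(w)$.
By~(\ref{basicu}),
\begin{equation}\label{firstmoment}
\int\E_h[Z]\,d\nu=(1-s)I^2.
\end{equation}

Distinguishing the order of the visits to $w$ and $w'$, we get in the same way
\begin{align*}
\E_h[V(w)V(w')\mathbf 1_{X_T=x}]&\leq(1-s)h(x)G(w,w')\big(G(w)G(w',x)+G(w')G(w,x)\big),\\
\E_h[V'(w)V'(w')\mid X_T=x]&\leq h(x)^{-1}G(w,w')\big(G(x,w')h(w)+G(x,w)h(w')\big).
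\end{align*}
The two terms of the first line contribute equally after summation over $w$ and $w'$.
Put $\psi=(G*G)/I$ and $w'=wz$. Then
$$\E_h[Z^2]\leq2(1-s)I\sum_{w,z}W(z)\,u(w)u(wz)\big(u(w)+\psi(z)G(w)h(wz)\big).$$
We integrate the two parts of this sum against $\nu$.
By Proposition~\ref{propsquare} and Cauchy--Schwarz,
$$\int\sum_{w,z}W(z)u(w)^2u(wz)\,d\nu\leq M\int\|u^2\|_2\|u\|_2\,d\nu\leq M\sqrt{JI}.$$
For the second part, fix $z$. Since $\int h(wz)^2d\nu=1$, we have
$$\int\sum_wu(w)u(wz)\,G(w)h(wz)\,d\nu\leq\Big(\int\sum_wu(w)^2u(wz)^2d\nu\Big)^{1/2}\sqrt I\leq\sqrt{JI}.$$
Moreover, $\sum_zW(z)\psi(z)=\langle W*G,G\rangle/\|G\|_2^2\leq M$.
Altogether,
$$\int\E_h[Z^2]\,d\nu\leq4M(1-s)I\sqrt{JI}.$$
The left side is at least the square of~(\ref{firstmoment}), which gives the result.
\end{proof}

\subsection{Cut points and stabilizers}
Define
$$c(h)=\limsup_{w\to\infty}q_w(e).$$
Thus $c(h)>0$ means that there are infinitely many points which the $h$-process visits with probability bounded below.
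We think of them as approximate cut points.

\begin{lemma}\label{lemmacutpoints}
If $(R-r)I(r)^2$ does not tend to $0$ as $r\to R$, then $c(h)>0$ on a set of positive $\nu$-measure.
\end{lemma}

\begin{proof}
By Proposition~\ref{propsecondmoment}, there are $\epsilon>0$ and a sequence of values of $r$ along which $I(r)\to\infty$ and $J(r)\geq2\epsilon^2I(r)$.
For these values, let $A=\{w:u_{r,h}(w)\geq\epsilon\}$, which is almost surely finite.
By~(\ref{basicu}), $J\leq\epsilon^2I+G_*^4\int|A|\,d\nu$. So
\begin{equation}\label{manycutpoints}
\int|A|\,d\nu\geq\epsilon^2G_*^{-4}I.
\end{equation}

Let $Z_A=\sum_{w\in A}V(w)$, so that $\E_h[Z_A]\geq\epsilon|A|$.
Ordering pairs of visits and using Cauchy--Schwarz,
$$\epsilon^2|A|^2\leq\E_h[Z_A^2]\leq2\sum_{w,w'\in A}G_r(w)G_r(w,w')h(w')\leq2|A|\Big(\sum_{w,w'}G_r(w)^2G_r(w,w')^2h(w')^2\Big)^{1/2}.$$
Divide by $|A|$, square and integrate.
This yields $\int|A|^2d\nu\leq4\epsilon^{-4}I^2$.
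Together with~(\ref{manycutpoints}) and the Paley--Zygmund inequality, it shows that $\nu(|A|\geq c_1I(r))\geq c_2$, where $c_1,c_2>0$ do not depend on $r$.

Now $A$ is contained in $\{w:q_w(e)\geq\epsilon/G_*\}$, a set which does not depend on $r$.
Since $I(r)\to\infty$, this set is infinite with probability at least $c_2$.
\end{proof}

\begin{lemma}\label{lemmastabilizer}
For $\nu$-almost every $h$ with $c(h)>0$, every subgroup leaving $h$ invariant under left translation is finite.
\end{lemma}

\begin{proof}
By~(\ref{hitting}), $\limsup_wq_w(x)=c(h_x)$ for every $x$.
Away from $w$, the function $q_w$ satisfies the mean value property for the $h$-process, and it is bounded by $1$.
The reverse Fatou lemma thus gives $c(h)\leq\E_h[c(h_{X_1})]$, whence
$$c(h)^2\leq\E_h[c(h_{X_1})]^2\leq\E_h[c(h_{X_1})^2].$$
By~(\ref{stationary}), the two extreme terms have the same integral, so both inequalities are almost surely equalities.
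Therefore $c(h_x)=c(h)$ almost surely for $x$ in the support of $\mu$.
By admissibility and~(\ref{conformal}), this holds for all $x$.

Fix $h$ with this property and with $c=c(h)>0$.
Choose $w_n\to\infty$ such that $q_{w_n}(e)\to c$ and $q_{w_n}$ converges pointwise.
The limit satisfies the mean value property everywhere, is at most $c$, and equals $c$ at $e$.
By the maximum principle,
$$q_{w_n}(x)\longrightarrow c\quad\text{for every }x\in\Gamma.$$

Suppose that $h$ is left invariant under a subgroup $H'$, and let $E\subset H'$ be finite and non-empty.
Let $N_n$ be the number of points of $Ew_n$ visited by the $h$-process.
For $k\in H'$, invariance gives $q_{kw_n}(e)=q_{w_n}(k^{-1})$.
Hence $\E_h[N_n]\to c|E|$.
On the other hand, ordering the first visits and using invariance again,
$$\E_h[N_n^2]\leq2\sum_{k,k'\in E}q_{k'w_n}(kw_n)=\frac2{G_*}\sum_{k,k'\in E}G_R(w_n^{-1}k^{-1}k'w_n).$$
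Let $D$ be the number of $x$ with $G_R(x)>c^2G_*/4$, which is finite by Lemma~\ref{lemmatransient}.
For fixed $k$, the elements $w_n^{-1}k^{-1}k'w_n$ are distinct.
So $\E_h[N_n^2]\leq c^2|E|^2/2+2D|E|$.
Letting $n\to\infty$ in $\E_h[N_n]^2\leq\E_h[N_n^2]$, we get $|E|\leq4D/c^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGreen1}]
By~(\ref{basicu}), $J\leq G_*^2I$, so Proposition~\ref{propsecondmoment} gives $(1-r/R)I(r)^2\leq4MG_*$.
If $\Gamma$ is not almost C*-simple, take the conformal measure provided by the second part of Lemma~\ref{lemmaconformal}.
Lemma~\ref{lemmastabilizer} shows that $c(h)=0$ almost surely.
By Lemma~\ref{lemmacutpoints}, $(R-r)I(r)^2\to0$.
\end{proof}

\section{Construction of a square root singularity}\label{Sectionconstruction}
We now prove Theorem~\ref{thmGreen2}.
Let $\Gamma=\Gamma_0\times\Lambda$, acting through $\Lambda$ on a topologically free extreme boundary $X$.
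We treat two cases in parallel.
In \emph{Case I}, $\Gamma_0$ is trivial and we want a summable weight.
In \emph{Case II}, $\Gamma_0$ is any C*-simple group.

For a weight $a$, let $g_a(z)=\tau((z-a)^{-1})$ for $\mathrm{Re}\,z>\|a\|$.
For $\theta,\gamma>0$, set
$$\Phi_\theta(\gamma)=\frac{\sqrt{1+2\theta\gamma^2}-1}{\gamma}\quad\text{in Case I},\qquad\Phi_\theta(\gamma)=\theta\gamma\quad\text{in Case II}.$$
These are the $R$-transforms of the arcsine and semicircle laws of variance $\theta$.
Write $\|\cdot\|_{C^2}$ for the largest of the sup norms of a function and its first two derivatives on $[1/2,1]$.
In both cases, there is a constant $C_0$ such that
\begin{equation}\label{Phi}
0<\Phi_\theta'\leq\theta,\qquad\|\Phi_\theta(\gamma)-\theta\gamma\|_{C^2}\leq C_0\theta^2\qquad(0<\theta\leq1).
\end{equation}

\subsection{Adding almost free generators}

\begin{lemma}\label{lemmanoise}
Let $a$ be a finitely supported weight and let $\theta>0$.
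There are finitely supported weights $\sigma_k$ with $\|\sigma_k\|\leq2\sqrt\theta$, and with $\|\sigma_k\|_1=\sqrt{2\theta}$ in Case I, having the following properties.
Let $\omega>\|a\|$, $\gamma=g_a(\omega)$ and $z=\omega+\Phi_\theta(\gamma)$. Then
\begin{enumerate}
\item $\limsup_k\|a+\sigma_k\|\leq z$,
\item if $\omega\geq\|a\|+2\sqrt\theta$, then $g_{a+\sigma_k}(z)\to\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_k$ be finite symmetric sets containing $e$ and increasing to $\Gamma$.
All the objects below depend on $k$, and $o(1)$ denotes a term whose norm tends to $0$ as $k\to\infty$.

In Case I, let $N=1$ and $y_1=e$.
In Case II, apply Theorem~\ref{thmKennedy}(4) to the sum of the non-trivial elements of $E_k\cap\Gamma_0$.
By positivity of the entries, we get $u_1,\dots,u_m\in\Gamma_0$ with $\|\frac1m\sum_iu_i^{-1}bu_i\|\leq1/k$ for each of these elements $b$.
Repeating the list, we may assume $m\geq k$.
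Let $y_1,\dots,y_N$ be the list of the $N=m^2$ products $u_iu_{i'}^{-1}$, which is stable under inversion.
Then
\begin{equation}\label{Powers}
\Big\|\frac1{2N}\sum_{j=1}^N\big(y_j^{-1}by_j+y_jby_j^{-1}\big)\Big\|\leq\frac1k\qquad\text{for }b\in E_k\cap\Gamma_0,\ b\neq e.
\end{equation}

Fix $\xi_0\in X$, and let $E'$ be the projection of $E_k$ to $\Lambda$.
By topological freeness, the points fixed by no non-trivial element of $E'$ form a dense open set, which is infinite.
Choose $2N$ such points one after the other, each outside the $E'$-translates of $\xi_0$ and of the previous ones.
They have neighbourhoods $U_j$, indexed by $j\in\{\pm1,\dots,\pm N\}$, such that for $b\in E'$,
\begin{equation}\label{disjoint}
b\xi_0\notin U_j,\qquad bU_i\cap U_j=\emptyset\ \text{ unless $b=e$ and $i=j$}.
\end{equation}
For $j>0$, choose $l_j\in\Lambda$ with $l_j(X\setminus U_{-j})\subset U_j$, and set $x_j=(y_j,l_j)$ and $x_{-j}=x_j^{-1}$.

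Let $\Gamma$ act on $\ell^2(\Gamma)$ by left translation.
For $j>0$, let $P_j$ be multiplication by the indicator function of $\{x:x\xi_0\in U_j\}$, and let $P_{-j}=x_j^{-1}(1-P_j)x_j$.
Then $P_{-j}$ is multiplication by the indicator function of a subset of $\{x:x\xi_0\in U_{-j}\}$.
The $2N$ projections $P_j$ are therefore mutually orthogonal, and $x_j^{-1}P_jx_j=1-P_{-j}$ for all $j$, positive or negative.
Summing over all $2N$ indices, define
$$P=\sum_jP_j,\qquad L=\sqrt{\frac\theta{2N}}\sum_jP_jx_j,\qquad\sigma_k=\sqrt{\frac\theta{2N}}\sum_jx_j.$$
Then
$$L=PL,\qquad L+L^*=\sigma_k,\qquad L^*L=\theta\Big(1-\frac P{2N}\Big).$$
In particular $\|L\|\leq\sqrt\theta$, and $\sigma_k$ has the announced norms.

Let $b\in E_k$. By~(\ref{disjoint}), $Pb\delta_e=0$, and $PbP=0$ if $b\notin\Gamma_0$.
If $b\in\Gamma_0\setminus\{e\}$, then $b$ commutes with every $P_j$.
So the entries of $L^*bL$ are dominated by those of $\frac\theta{2N}\sum_jx_j^{-1}bx_j$, and~(\ref{Powers}) gives $\|L^*bL\|\leq\theta/k$.
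By density, every $b$ in the reduced C*-algebra satisfies
\begin{equation}\label{almostfree}
Pb\delta_e=o(1),\qquad L^*bL=\tau(b)L^*L+o(1),
\end{equation}
and also $PbP=\tau(b)P+o(1)$ in Case I.

Let $\beta=\Phi_\theta(\gamma)/2$ in Case I, so that $\beta(1+\beta\gamma)=\theta\gamma/2$, and let $\beta=0$ in Case II.
Set
$$B_0=(\omega-a)^{-1},\qquad B=(\omega-a+\beta P)^{-1}=B_0-\beta BPB_0.$$
In Case I, we have $PB_0P=\gamma P+o(1)$, hence $(1+\beta\gamma)BP=B_0P+o(1)$.
By~(\ref{almostfree}),
$$L^*BL=\frac{\gamma}{1+\beta\gamma}\cdot\frac\theta2(2-P)+o(1)=\beta(2-P)+o(1).$$
In Case II, $B=B_0$ and $N\to\infty$, so $L^*BL=\theta\gamma+o(1)$.
In both cases, $L^*BL=\Phi_\theta(\gamma)-\beta P+o(1)$, and therefore
\begin{equation}\label{factorization}
(1-BL)^*B^{-1}(1-BL)=B^{-1}-L-L^*+L^*BL=z-a-\sigma_k+o(1).
\end{equation}
The left side is a positive operator, which proves~(1).

Under the assumption of~(2), $\|BL\|\leq1/2$.
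So the left side of~(\ref{factorization}) has the uniformly bounded inverse $(1-BL)^{-1}B(1-L^*B)^{-1}$.
By~(\ref{almostfree}), $B\delta_e=B_0\delta_e+o(1)$ and $L^*B\delta_e=o(1)$.
Hence $(1-L^*B)^{-1}\delta_e=\delta_e+o(1)$, and
$$g_{a+\sigma_k}(z)=\langle B_0\delta_e,\delta_e\rangle+o(1)=\gamma+o(1).\qedhere$$
\end{proof}

\subsection{Iteration}
Call a finitely supported weight $a$ \emph{regular} if $g_a(\omega)>1$ for some $\omega>\|a\|$.
The function $g_a$ is decreasing and convex on $(\|a\|,\infty)$.
If $a$ is regular, its inverse function $K_a$ is thus defined on an interval $(0,1+\epsilon)$.
It is real analytic and convex, with negative derivative.

\begin{lemma}\label{lemmaadditive}
Let $a$ be regular and let $0<\theta<-K_a'(1)$, $\theta\leq1$.
Then $a+\sigma_k$ is regular for large $k$, and $\|K_{a+\sigma_k}-K_a-\Phi_\theta\|_{C^2}\to0$.
\end{lemma}

\begin{proof}
Let $\tilde K=K_a+\Phi_\theta$.
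By convexity of $K_a$ and~(\ref{Phi}), $\tilde K'<0$ on $(0,1+\epsilon]$ for some $\epsilon>0$.
Lemma~\ref{lemmanoise}(1), applied with $\omega=K_a(1+\epsilon)$, gives $\limsup_k\|a+\sigma_k\|\leq z_0:=\tilde K(1+\epsilon)$.
So on each compact subset of $\{\mathrm{Re}\,z>z_0\}$, the functions $g_{a+\sigma_k}$ are eventually defined and uniformly bounded.

By Lemma~\ref{lemmanoise}(2), any holomorphic limit point $g$ satisfies $g(\tilde K(\gamma))=\gamma$ for small $\gamma>0$.
By analyticity, this holds for all $\gamma\in(0,1+\epsilon)$.
Hence $g_{a+\sigma_k}$ converges to the inverse function of $\tilde K$, with all derivatives, locally uniformly on $(z_0,\infty)$.
The lemma follows by passing to inverse functions.
\end{proof}

We use this lemma to drive the slope at $\gamma=1$ to zero while keeping the second derivative positive.

\begin{proof}[Proof of Theorem~\ref{thmGreen2}]
Enumerate $\Gamma$ as $\{v_0,v_1,\dots\}$, and put $C_1=C_0+1$ and $\eta=1/(2C_1)$.
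We construct regular weights $a_n$, and write $K_n=K_{a_n}$ and $m_n=-K_n'(1)>0$.
Start with $a_0=\delta_e$, so that $K_0(\gamma)=1+1/\gamma$ and $m_0=1$.

Given $a_n$ with $m_n\leq1$, let $\theta_n=\eta m_n$, and set
$$a_{n+1}=a_n+\sigma+\epsilon_n(\delta_{v_n}+\delta_{v_n^{-1}}).$$
Here $\sigma$ is one of the weights associated with $a_n$ and $\theta_n$ in Lemma~\ref{lemmanoise}, and $0<\epsilon_n\leq2^{-n}$.
By Lemma~\ref{lemmaadditive} and~(\ref{Phi}), we can choose $\sigma$, and then $\epsilon_n$, so that $a_{n+1}$ is regular and
\begin{equation}\label{step}
\|K_{n+1}(\gamma)-K_n(\gamma)-\theta_n\gamma\|_{C^2}\leq C_1\theta_n^2\leq\theta_n/2.
\end{equation}
In particular $m_{n+1}\leq(1-\eta/2)m_n$.
Thus $\theta_n$ decays exponentially, and $\sum_n\theta_n\leq2$.

By~(\ref{step}), $K_n$ converges in $C^2([1/2,1])$ to a function $K$ such that
$$K'(1)=0,\qquad K''\geq K_0''-1\geq1.$$
Since $\sum_n\sqrt{\theta_n}<\infty$, the sequence $a_n$ converges in operator norm to an everywhere positive weight $\mu$.
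In Case I, it also converges in $\ell^1(\Gamma)$.

We have $\|a_n\|<K_n(1)$, so $\|\mu\|\leq K(1)$.
For $\gamma\in[1/2,1)$ we have $K(\gamma)>K(1)$.
We may therefore pass to the limit in $g_{a_n}(K_n(\gamma))=\gamma$ and obtain $g_\mu(K(\gamma))=\gamma$.
Differentiating this identity and expanding $K$ at $1$, we find
$$-g_\mu'(z)\sim\big(2K''(1)(z-K(1))\big)^{-1/2}\qquad\text{as }z\downarrow K(1).$$
In particular, $K(1)$ lies in the spectrum of $\mu$, so $K(1)=\|\mu\|=1/R_\mu$.
Since $I(r)=\tau((1-r\mu)^{-2})=-r^{-2}g_\mu'(1/r)$, the theorem follows.
In Case I, we divide $\mu$ by its total mass.
\end{proof}

\section{From the Green function to the local limit theorems}\label{SectionTauberian}
Let $\mu$ be a weight and let $R=R_\mu$.
Let $\rho$ be the spectral measure of $R\mu$ at $\delta_e$.
It is carried by $[-1,1]$, and $R^np_n(e,e)=\int t^nd\rho(t)$.

\begin{proof}[Proof of Theorem~\ref{thmnecessary}]
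The sequence $R^{2n}p_{2n}(e,e)$ is non-increasing, and it dominates $R^{2n+1}p_{2n+1}(e,e)$.
For $n\geq2$ and $r_n=R(1-1/n)$, we thus have
$$n^2R^{2n}p_{2n}(e,e)\lesssim\sum_{j\leq n}(2j+1)r_n^{2j}p_{2j}(e,e)\leq I(r_n).$$
By Theorem~\ref{thmGreen1}, the right side is $O(\sqrt n)$, and it is $o(\sqrt n)$ unless $\Gamma$ is almost C*-simple.
\end{proof}

The following argument is that of \cite[Section~9]{GouezelLalley}.

\begin{lemma}\label{lemmaTauberian}
If $\mu(e)>0$ and $(R-r)I(r)^2$ has a finite positive limit as $r\to R$, then $\mu$ satisfies the $3/2$ law.
\end{lemma}

\begin{proof}
The operator $\mu-\mu(e)\delta_e$ has non-negative entries, so its norm is $\|\mu\|-\mu(e)$.
Hence $\rho$ is carried by $[-1+2R\mu(e),1]$.
Therefore $R^np_n(e,e)$ differs by an exponentially small term from the non-increasing sequence $b_n=\int_{[0,1]}t^nd\rho(t)$.

Karamata's Tauberian theorem \cite[Corollary~1.7.3]{BGT}, applied to the series $I(r)$, gives $\sum_{j\leq n}(j+1)b_j\sim A\sqrt n$ for some $A>0$.
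For fixed $t>1$, summing over $n<j\leq tn$ and using monotonicity, we get
$$(1+o(1))\,b_{\lfloor tn\rfloor}\leq\frac{2A(\sqrt t-1)}{t^2-1}\,n^{-3/2}\leq(1+o(1))\,b_n.$$
Letting $t$ decrease to $1$ shows that $b_n\sim\frac A2n^{-3/2}$.
\end{proof}

Finally, the $3/2$ law lifts along finite normal subgroups.
If $N\lhd\Gamma$ is finite and $\mu$ is an admissible weight on $\Gamma/N$, then $\tilde\mu(x)=\mu(xN)/|N|$ is an admissible weight on $\Gamma$.
It has the same norm and the same total mass as $\mu$, and $\tilde\mu^{*n}(e)=\mu^{*n}(e)/|N|$ for $n\geq1$.

\begin{proof}[Proof of Theorem~\ref{thmcriterion}]
Suppose that $\Gamma$ is almost C*-simple.
Apply Theorem~\ref{thmGreen2} and Lemma~\ref{lemmaTauberian} with $\Gamma_0=\Gamma/\Rad(\Gamma)$ and $\Lambda=F_2$, and lift the resulting weight to $\Gamma\times F_2$.

Conversely, suppose that $\Gamma\times F_2$ carries an admissible weight satisfying the $3/2$ law.
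This group is non-amenable, so it is almost C*-simple by Theorem~\ref{thmnecessary}.
An amenable persistent subgroup of $\Gamma$ would also be one in $\Gamma\times F_2$.
By Lemma~\ref{lemmapersistent}, $\Gamma$ is almost C*-simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmboundary}]
The group $\Gamma$ contains $F_2$, so one implication is given by Theorem~\ref{thmnecessary}.
Suppose that $\Gamma$ is almost C*-simple.
By Lemma~\ref{lemmafree}, its quotient $\Lambda$ by a finite normal subgroup has a topologically free extreme boundary.
Theorem~\ref{thmGreen2}, with $\Gamma_0$ trivial, and Lemma~\ref{lemmaTauberian} give an admissible symmetric probability measure on $\Lambda$ satisfying the $3/2$ law.
Its lift to $\Gamma$ has the same properties.
\end{proof}

\end{document}
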